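\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[T1]{fontenc}
\usepackage[margin=2.8cm]{geometry}
\usepackage{hyperref}

\swapnumbers
\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\para}[1]{\refstepcounter{subsection}\medskip\noindent
{\bf\thesubsection\ #1.}}

\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Isom}{Isom}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Perf}{Perf}
\DeclareMathOperator{\Coh}{Coh}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\colim}{colim}
\DeclareMathOperator{\length}{length}
\DeclareMathOperator{\id}{id}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}
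\newcommand{\sX}{\mathscr X}
\newcommand{\sY}{\mathscr Y}
\newcommand{\sHom}{\mathscr H\!om}
\newcommand{\cO}{\mathcal O}
\newcommand{\GG}{\mathbb G}
\newcommand{\PP}{\mathbb P}
\newcommand{\Aff}{\mathbb A}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fq}{\mathfrak q}
\newcommand{\Bgm}{B_{\mathrm{gm}}}

\begin{document}

\begin{center}
{\bf\LARGE Fixed point stacks and homotopy fixed points}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\bigskip

\begin{center}
\begin{minipage}{14cm}
{\small {\bf Abstract.} We prove an algebro-geometric form of the Sullivan
conjecture. Let a flat linear group scheme $G$ act on a finitely presented
algebraic stack $\sX$ with affine diagonal. We show that the fixed point stack
is an $\Aff^1$-deformation retract of the stack of equivariant morphisms from
the infinite Stiefel variety to $\sX$. This is proved for all $G$ when $\sX$ is
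smooth, or a quotient stack, or has a good moduli space, and for all $\sX$ when
$G$ is a split torus or $\GL_r$. The main step is a Hartogs theorem: perfect
complexes, and morphisms to stacks, extend across closed subsets of infinite
codimension.}
\end{minipage}
\end{center}

{\let\thefootnote\relax
\footnotetext{2020 Mathematics Subject Classification: Primary: 14A20,
Secondary: 14L30, 14F08, 14J60}
\footnotetext{Keywords: fixed point stack, homotopy fixed points, classifying
space, Babylonian tower, Tannaka duality}}

\section{Introduction}

\para{Context and motivation}
A group scheme $G$ acting on an algebraic stack $\sX$ has a fixed point stack
$\sX^G$, whose objects are the sections of $[\sX/G]\to BG$. With localization
formulas in view, Romagny~\cite{Ro22} proved general algebraicity and smoothness
theorems for $\sX^G$. The equivariant theories in which these formulas are
stated use a different model for $BG$. Following Totaro~\cite{To99},
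Edidin--Graham~\cite{EG98} and Morel--Voevodsky~\cite{MV99}, one takes the
quotient $\Bgm G$ of a contractible ind-variety $EG$ on which $G$ acts freely.
This gives a second notion of fixed point, namely an equivariant morphism
$EG\to\sX$. We call it a {\em homotopy fixed point}.

In topology, the comparison of fixed points with homotopy fixed points is the
Sullivan conjecture, proved by Miller, Carlsson and Lannes \cite{Mi84},
\cite{Ca91}, \cite{La92}. It is a statement about $p$-groups and $p$-completions,
and it fails for general groups. For instance, Sullivan~\cite{Su70} constructed
self-maps of $BSU(2)$ which are not homotopic to maps induced by homomorphisms.
In this article we show that in algebraic geometry the comparison holds for all
linear groups, over any base, and without completion. Thus $\sX^G$ also solves
the problem of classifying, up to homotopy, the families of objects of $\sX$
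parametrized by $\Bgm G$.

\para{Main results}
Let $S$ be a scheme and $G\subset\GL_{r,S}$ a closed subgroup scheme, flat and
finitely presented over $S$. Let $M_n$ be the $S$-scheme of $r\times n$ matrices
and $E_n\subset M_n$ the open subscheme of matrices of rank $r$. We embed $M_n$
in $M_{n+1}$ by adding a zero column. Then $EG=\colim E_n$ and
$\Bgm G=\colim E_n/G$. If $G$ acts on an $S$-stack $\sX$, we write
$\sHom^G(-,\sX)$ for the stack of equivariant morphisms, and we set
\[
\sX^G=\sHom^G(S,\sX),\qquad \sX^{hG}=\lim_n\,\sHom^G(E_n,\sX).
\]
Pullback along the projections $E_n\to S$ defines $\iota:\sX^G\to\sX^{hG}$.

We say that a stack $\sX$ of finite type with affine diagonal over an
algebraically closed field satisfies {\em condition} (R) if there exist:
\begin{itemize}
\item a morphism $\sX\to N$ to a quasi-separated algebraic space of finite type,
and an \'etale surjection $N'\to N$ with $N'$ affine;
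\item a representable morphism from $\sX\times_NN'$ to a smooth stack of finite
type with affine diagonal.
\end{itemize}
Taking for $N$ a point, we see that (R) holds for smooth stacks and for quotient
stacks $[Y/\GL_m]$ of algebraic spaces, with arbitrary singularities. It also
holds for stacks with a good moduli space (\cite{AHR20}, Th.~4.12) and for
separated Deligne--Mumford stacks (\cite{AV02}, Lemma~2.2.3), because these are
quotient stacks \'etale-locally on their moduli spaces.

Our main result is proved in Subsection~\ref{ss:retraction}.

\begin{theorem}\label{th-1}
Let $\sX$ be an algebraic stack of finite presentation over $S$, with affine
diagonal and with an action of $G$. Assume that
\begin{itemize}
\item[\rm(i)] the geometric fibres of $\sX\to S$ satisfy {\rm(R)}, or
\item[\rm(ii)] $G$ contains the group $\GG_m$ of scalar matrices.
\end{itemize}
Then $\sX^G$ is an $\Aff^1$-deformation retract of $\sX^{hG}$. More precisely,
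there are canonical morphisms
\[
\rho:\sX^{hG}\to\sX^G,\qquad h:\Aff^1\times\sX^{hG}\to\sX^{hG}
\]
with $\rho\iota\simeq\id$, $h(1,-)\simeq\id$, $h(0,-)\simeq\iota\rho$ and
$h\circ(\id\times\iota)\simeq\iota\circ\mathrm{pr}_2$.
\end{theorem}

The group $G$ need not be reductive, smooth or connected. Case (ii) covers split
tori, embedded as diagonal matrices, as well as $\GL_r$ and its parabolic
subgroups. We do not prove the theorem when both (i) and (ii) fail.

For $\sX=BH$ we obtain the following classification; see~\ref{ss:applications}.
Two torsors on $\Bgm G$ are called {\em homotopic} if they are connected by a
chain of torsors on $\Aff^1\times\Bgm G$.

\begin{corollary}\label{cor-torsors}
Let $G\subset\GL_r$ and $H$ be affine group schemes of finite type over an
algebraically closed field $k$.
\begin{itemize}
\item[\rm(1)] Every $H$-torsor on $\Bgm G$ is homotopic to the torsor induced by
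a homomorphism $G\to H$.
\item[\rm(2)] If $G$ is linearly reductive and $H$ is smooth, this homomorphism
is unique up to conjugation by $H(k)$.
\item[\rm(3)] If moreover $G$ contains the scalars, the two torsors are
isomorphic.
\end{itemize}
\end{corollary}

These results come from extension theorems in which no group appears. A
{\em tower} is a sequence of closed immersions of affine schemes
$V_0\subset V_1\subset\cdots$, together with quasi-compact opens $U_n\subset V_n$
such that $U_n=U_{n+1}\cap V_n$. We set $Z_n=V_n\setminus U_n$. The tower is:
\begin{itemize}
\item {\em regular} if the $V_n$ are regular noetherian schemes over a field and
$\codim(Z_n,V_n)\to\infty$;
\item {\em smooth over} an affine scheme $T$ if it is a tower of smooth
$T$-schemes and $\inf_{t\in T}\codim(Z_{n,t},V_{n,t})\to\infty$.
\end{itemize}
The empty set has infinite codimension. An object on $U_\infty$ or $V_\infty$
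means a compatible system of objects on the $U_n$ or the $V_n$; for example
$\Hom(U_\infty,\sX)=\lim\Hom(U_n,\sX)$. We write $\Perf^{[a,b]}$ for the
$\infty$-category of perfect complexes of Tor-amplitude in $[a,b]$. Pullbacks of
complexes are derived. The next two theorems are proved in
Subsections~\ref{ss:tannaka} and~\ref{ss:end-perf}.

\begin{theorem}\label{th-2}
Let $\sX$ be an algebraic stack of finite presentation with affine diagonal over
an affine scheme $T$, whose geometric fibres satisfy {\rm(R)}. For every smooth
tower over $T$, the restriction
$\Hom_T(V_\infty,\sX)\to\Hom_T(U_\infty,\sX)$ is an equivalence.
\end{theorem}

\begin{theorem}\label{th-3}
For every regular tower and all integers $a\le b$, the restriction
$\Perf^{[a,b]}(V_\infty)\to\Perf^{[a,b]}(U_\infty)$ is an equivalence.
\end{theorem}

\para{Main ideas of the proofs}
If a homotopy fixed point extends from $E_\infty$ to $M_\infty$, then the
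homotheties contract it to its value at the origin, which is a fixed point. So
the problem is to extend. For a perfect complex $K$ in degrees $\le0$, the
obstruction is $H^1(U_n,K)$. If this module is nonzero, then finitely many
equations on the normal directions to $V_n$ in $V_m$ force it to persist, and
their number does not depend on $m$. This bounds the codimension of $Z_m$, which
is absurd. Tannaka duality then yields Theorem~\ref{th-2} for smooth stacks and
for algebraic spaces over a field, and d\'evissage yields condition (R). A local
Lefschetz lemma allows us to pass to an arbitrary base. In case (ii), the same
lemma reduces us to a linear subspace of $M_\infty$ of infinite dimension, which
we choose so that it maps into a smooth stratum of $\sX$.

\para{Comments on related work}
For $G=\GG_m$ and $H=\GL_m$, Corollary~\ref{cor-torsors} is the Babylonian tower
theorem of Barth--Van de Ven, Tyurin and Sato \cite{BV74}, \cite{Ty76},
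\cite{Sa77}: vector bundles on $\PP^\infty$ split. Vector bundles on infinite
Grassmannians are treated in \cite{Sa77} and \cite{DP03}, and principal bundles
on projective spaces in \cite{BCT09}. The closest predecessor of
Theorems~\ref{th-2} and~\ref{th-3} is Flenner's tower theorem on the punctured
spectrum~\cite{Fl85}. The idea of comparing the number of obstructions with the
number of normal directions is taken from there and from Coand\u{a}~\cite{Co10}.
We apply it to the cohomology of a complex, which lets us treat arbitrary closed
subsets $Z_n$ and, later, nonlinear targets. Related uniformity results for
sheaves on projective spaces are due to Erman, Sam and Snowden~\cite{ESS19}.

The method of constructing morphisms from functors on perfect complexes is
Bhatt's~\cite{Bh16}. Lemma~\ref{lefschetz} is modelled on the local Lefschetz
theory of \cite{SGA2}. The topological counterpart of
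Corollary~\ref{cor-torsors} for finite $p$-groups is the theorem of Dwyer and
Zabrodsky~\cite{DZ87}. Note that $\sX^{hG}$ is made of actual morphisms. We make
no claim about mapping spaces in the motivic homotopy category, where the target
is first replaced by its $\Aff^1$-localization.

\para{Organization of the paper}
Section~\ref{s:perf} treats perfect complexes, Section~\ref{s:stacks} morphisms
to stacks, and Section~\ref{s:fixed} fixed points and the applications.

\section{Perfect complexes in infinite codimension}\label{s:perf}

In this section we prove Theorem~\ref{th-3}. After some reductions
in~\ref{ss:reductions}, we establish the key estimate in~\ref{ss:jump} and we
apply it in~\ref{ss:end-perf}.

\subsection{First reductions}\label{ss:reductions}

After a shift, we may assume that the interval of amplitude is $[-a,0]$ with
$a\ge0$. We use the following standard fact. Let $A$ be a noetherian ring of
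depth $\ge\delta$ along a closed subset $Z\subset\Spec(A)$, with complement $U$.
Let $L$ be a bounded complex of finite projective modules placed in degrees
$\ge-a$. Then $H^j_Z(L)=0$ for $j<\delta-a$, so that
\begin{equation}\label{depth}
H^j(L)\xrightarrow{\ \sim\ }H^j(U,L)\qquad\text{for } j\le\delta-a-2 .
\end{equation}
Apply this to $K^\vee\otimes K'$, where $K,K'$ have amplitude in $[-a,0]$. We see
that the functor $\Perf^{[-a,0]}(A)\to\Perf^{[-a,0]}(U)$ is fully faithful if
$\delta\ge a+2$.

Now fix a regular tower and set $\delta_n=\codim(Z_n,V_n)$. By the above, the
functor of Theorem~\ref{th-3} is fully faithful. Moreover, an object $(K_n)$ of
$\Perf^{[-a,0]}(U_\infty)$ lies in its essential image as soon as each $K_n$, for
$n$ large, extends to an object of $\Perf^{[-a,0]}(V_n)$.

\begin{lemma}\label{model}
Let $A$ be a regular noetherian ring, $U\subset\Spec(A)$ an open subscheme and
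$K\in\Perf^{[-a,0]}(U)$. There is a bounded complex $L$ of finite projective
$A$-modules, placed in degrees $\ge-a$, such that $L_{|U}\simeq K$.
\end{lemma}

\begin{proof}
The dual $K^\vee$ has coherent cohomology in degrees $\le a$. Extend it to a
bounded complex of finite $A$-modules and apply $\tau^{\le a}$. Since $A$ is
regular, the result is represented by a bounded complex of finite projective
modules in degrees $\le a$. We let $L$ be its dual.
\end{proof}

\subsection{The dimension of a jump locus}\label{ss:jump}

\begin{proposition}\label{jump}
Let $A$ be a noetherian local ring with a coefficient field $k$. Let
$y_1,\dots,y_e$ be a regular sequence in $\fm_A$ and $R=A/(y)$. Let $L$ be a
bounded complex of finite free $A$-modules and $H^j=H^j(L\otimes_AR)$. Assume
that $H^1$ is nonzero of finite length, and set
\[
c=\length\Hom_R(H^0,H^1)+\length\Hom_R(H^1,H^2)<\infty .
\]
Then the closed set
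$D=\{\fq\in\Spec(A)\,;\,H^1(L\otimes\kappa(\fq))\ne0\}$ has dimension at least
$e-c$.
\end{proposition}

\begin{proof}
We may assume $e\ge c$. The ring $A$ is flat over $B=k[y_1,\dots,y_e]_{(y)}$. Let
$\fm$ be the maximal ideal of $B$ and $\ell=\dim_kH^1$. Fix $N\ge1$ and set
$\Lambda=B/\fm^N$.

\medskip
\noindent{\em Step 1: a minimal complex.}
The terms of $L\otimes_B\Lambda$ are flat, hence free, over $\Lambda$. In each
term of the complex of vector spaces $L\otimes_Bk$, choose a basis of a
complement to the cocycles, and lift it to $L\otimes_B\Lambda$. Since
$\fm\Lambda$ is nilpotent, these lifts and their differentials span a
contractible subcomplex which is termwise a direct summand. The quotient $C$ is
a complex of free $\Lambda$-modules, homotopy equivalent to $L\otimes_B\Lambda$
over $\Lambda$, whose differentials vanish modulo $\fm$. Thus $C^j/\fm C^j=H^j$.

Let $\fa\subset\fm\Lambda$ be the ideal generated by the matrix entries of
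$d^0:C^0\to C^1$ and $d^1:C^1\to C^2$. Set $\Lambda'=\Lambda/\fa$ and
$Q^j=H^j(L\otimes_B\Lambda')$. As $d^0$ and $d^1$ vanish over $\Lambda'$, the
module $Q^1$ is free of rank $\ell$ over $\Lambda'$, and the natural $A$-linear
maps $Q^j/\fm Q^j\to H^j$ are bijective for $j=0,1$.

\medskip
\noindent{\em Step 2: the ideal $\fa$ is generated by $c$ elements.}
Tensor $L$ over $B$ with the exact sequence
$0\to\fa/\fm\fa\to\Lambda/\fm\fa\to\Lambda'\to0$. We get an exact sequence of
complexes of $A$-modules, with $A$-linear connecting maps
$Q^j\to H^{j+1}\otimes_k\fa/\fm\fa$. Their targets are killed by $\fm$, so for
$j=0,1$ they induce $R$-linear maps
\[
\partial^j:H^j\longrightarrow H^{j+1}\otimes_k\fa/\fm\fa .
\]
Computing with $C$, we see that the matrix of $\partial^j$ over $k$ is the matrix
of $d^j$ modulo $\fm\fa$. The entries of these two matrices span $\fa/\fm\fa$.
Hence the $k$-linear map
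\[
(\fa/\fm\fa)^*\longrightarrow\Hom_R(H^0,H^1)\oplus\Hom_R(H^1,H^2),\qquad
\lambda\longmapsto\big((1\otimes\lambda)\partial^0,(1\otimes\lambda)\partial^1\big)
\]
is injective, and $\dim_k\fa/\fm\fa\le c$.

\medskip
\noindent{\em Step 3: counting lengths.}
By Step 2 we have $\Lambda'=B'/\fm^NB'$, where $B'$ is a quotient of $B$ of
dimension $\ge e-c$. After an extension of $k$, the graded ring of $B'$ contains
a polynomial ring on $e-c$ elements of degree one, by Noether normalization.
Therefore
\begin{equation}\label{lower}
\dim_kQ^1=\ell\cdot\dim_k\Lambda'\ge\ell\binom{N-1+e-c}{e-c}.
\end{equation}
Let $J\subset A$ be the ideal of elements $g$ such that
$g\cdot\id\in\End(L^1)$ is of the form $ds+s'd$, with $s:L^1\to L^0$ and
$s':L^2\to L^1$. It does not depend on $N$, and it kills $Q^1$. If $\fq\notin D$,
the minimal complex of $L_\fq$ is zero in degree $1$, so $J_\fq=A_\fq$. Thus
$V(J)\subset D$. Since $Q^1/\fm Q^1=H^1$ has length $\ell$, the $A$-module $Q^1$
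is generated by $\ell$ elements and $\fm_A^\ell Q^1\subset\fm Q^1$. It follows
that $\fm_A^{\ell N}Q^1=0$, and
\[
\dim_kQ^1\le\ell\cdot\length\big(A/(J+\fm_A^{\ell N})\big)=O(N^{\dim D}).
\]
We conclude by comparing with \eqref{lower} as $N\to\infty$.
\end{proof}

\subsection{Vanishing and extension}\label{ss:end-perf}

We fix $(K_n)\in\Perf^{[-a,0]}(U_\infty)$. Given a point of $V_n$, the local rings
of the $V_m$ ($m\ge n$) at this point form a regular tower, and so do their
completions. These operations do not decrease the $\delta_m$, and they commute
with $R\Gamma(U_m,K_m)$ by flat base change.

\begin{lemma}\label{vanishing}
If $\delta_n\ge a+4$, then $H^1(U_n,K_n)=0$.
\end{lemma}

\begin{proof}
By Lemma~\ref{model} and \eqref{depth}, this module is finitely generated.
Assume that it is nonzero, and complete the tower at a generic point of its
support. Now $V_n=\Spec(R)$ is complete local and $H^1(U_n,K_n)$ is nonzero of
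finite length.

Let $m\ge n$ and $V_m=\Spec(A)$. The ring $A$ is complete and contains a field,
so it has a coefficient field. The kernel of $A\to R$ is generated by a regular
sequence of length $e=\dim A-\dim R$. Choose $L$ for $K_m$ as in
Lemma~\ref{model}. By \eqref{depth} applied over $R$, we have
$H^j(L\otimes_AR)=H^j(U_n,K_n)$ for $j=0,1,2$. Hence the constant $c$ of
Proposition~\ref{jump} does not depend on $m$. Since $K_m$ has amplitude in
$[-a,0]$, the set $D$ is contained in $Z_m$. We obtain
\[
\delta_m\le\dim A-(e-c)=\dim R+c
\]
for all $m\ge n$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th-3}]
Dropping finitely many terms, we assume that $\delta_n\ge a+4$ for all $n$. Set
$\widetilde K_n=\tau^{\le0}R\Gamma(U_n,K_n)$. By Lemma~\ref{model} and
\eqref{depth}, this complex has bounded coherent cohomology, so it is perfect on
$V_n$. Its restriction to $U_n$ is $K_n$. It remains to see that its amplitude
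lies in $[-a,0]$.

For this we may localize the tower at a point of $V_n$. In a regular local
scheme, the codimension of a closed subset does not increase upon restriction to
a regular divisor. So we may insert intermediate terms, and assume that each
$V_m$ is a divisor $\{y=0\}$ in $V_{m+1}$. Let $P=R\Gamma(U_{m+1},K_{m+1})$ and
write $P/y$ for the cone of $y$ on $P$, so that $P/y=R\Gamma(U_m,K_m)$. By
Lemma~\ref{vanishing}, the cohomology of $\tau^{\ge1}P$ is in degrees $\ge2$.
Hence that of $(\tau^{\ge1}P)/y$ is in degrees $\ge1$, while that of
$(\tau^{\le0}P)/y$ is in degrees $\le0$. This proves that
$\widetilde K_{m+1}/y\simeq\widetilde K_m$.

Consequently, the ranks $b_j$ of the terms of a minimal free complex representing
$\widetilde K_m$ do not depend on $m$. They vanish for $j>0$. Suppose that
$b_j\ne0$ for some $j<-a$. The locus in $V_m$ where the two differentials adjacent
to degree $j$ vanish contains the closed point, and it is defined by
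$b_j(b_{j-1}+b_{j+1})$ equations. At each of its points, the fibre of
$\widetilde K_m$ has nonzero cohomology in degree $j$. So this locus lies in $Z_m$,
and $\delta_m\le b_j(b_{j-1}+b_{j+1})$ for all $m$. This is impossible.
\end{proof}

\section{Morphisms to algebraic stacks}\label{s:stacks}

We first give criteria for extension at a finite level. We then prove
Theorem~\ref{th-2} in~\ref{ss:tannaka}, and we remove condition (R) for
homogeneous morphisms in~\ref{ss:homogeneous}.

\subsection{Local criteria for extension}

Here $\sX$ is an algebraic stack of finite presentation with affine diagonal over
an affine scheme $T$, and all morphisms are over $T$.

\begin{lemma}\label{unique}
Let $V$ be an affine scheme and $U\subset V$ a quasi-compact open such that
$\Gamma(U,\cO)=\Gamma(V,\cO)$.
\begin{itemize}
\item[\rm(1)] The functor $\Hom(V,\sX)\to\Hom(U,\sX)$ is fully faithful.
\item[\rm(2)] Let $f:U\to\sX$ be a morphism, $v\in V$ a point and
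$\cO_{V,v}\to A$ a flat local homomorphism. If the pullback of $f$ to $U_A$
extends to $\Spec(A)$, then $f$ extends over a neighbourhood of $v$.
\end{itemize}
\end{lemma}

\begin{proof}
(1) The scheme of isomorphisms between two objects of $\sX(V)$ is affine over
$V$, so its sections over $U$ and over $V$ are the same.

(2) The hypothesis on $U\subset V$ is stable under flat base change. Hence by (1)
the extension carries a descent datum for $\cO_{V,v}\to A$. Since $\sX$ is a stack
for the fpqc topology (\cite{LMB00}, Cor.~10.7), the morphism $f$ extends over
$\Spec(\cO_{V,v})$. This extension spreads out by finite presentation.
\end{proof}

By (1), extensions over open subschemes of $V$ glue. So there is a largest open
subscheme of $V$ to which $f$ extends.

\begin{lemma}\label{lefschetz}
Let $A$ be a complete noetherian local ring with algebraically closed residue
field, $J\subset\fm_A$ an ideal, $R=A/J$, and $U\subset\Spec(A)$ an open
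subscheme. Assume that the $R$-modules $J^j/J^{j+1}$ are free, that
$H^0(U_R,\cO)=R$ and that $H^1(U_R,\cO)=0$. Let $f:U\to\sX$ be a morphism. If
$f_{|U_R}$ extends to $\Spec(R)$, then $f$ extends to $\Spec(A)$.
\end{lemma}

\begin{proof}
Let $Y\to\sX$ be a smooth surjection with $Y$ affine. Then $P=U\times_\sX Y$ is
smooth and affine over $U$. Since $R$ is strictly henselian, the given extension
lifts to a morphism $\Spec(R)\to Y$. This provides a section $s_1$ of $P$ over
$U_R$. The bundle $s_1^*\Omega^1_{P/U}$ is free, because it is the restriction of
the pullback of $\Omega^1_{Y/\sX}$ to $\Spec(R)$.

Let $U_j=U\times_A A/J^j$. The obstruction to lifting a section $s_j$ from $U_j$
to $U_{j+1}$ lies in
$H^1(U_R,(s_1^*\Omega^1_{P/U})^\vee\otimes J^j/J^{j+1})=0$. So there is a
compatible system $(s_j)$. By induction on $j$ we have $\Gamma(U_j,\cO)=A/J^j$.
Hence the $s_j$ define a morphism of $A$-algebras
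\[
\sigma:\Gamma(P,\cO)\longrightarrow\lim A/J^j=A .
\]
As $P\to U$ is affine, $P$ is the restriction of $\Spec\Gamma(P,\cO)$ to $U$.
Thus $\sigma$ defines a section $U\to P$. The composition $U\to P\to Y$ lifts $f$,
and it extends to $\Spec(A)$ by means of $\Gamma(Y,\cO)\to\Gamma(P,\cO)\to A$.
\end{proof}

\begin{lemma}\label{fibres}
Let $V$ be a smooth affine $T$-scheme and $U\subset V$ a quasi-compact open whose
complement has codimension $\ge3$ in each fibre. Then
$\Gamma(U,\cO)=\Gamma(V,\cO)$. A morphism $f:U\to\sX$ extends to $V$ provided it
extends on each geometric fibre of $V\to T$.
\end{lemma}

\begin{proof}
By noetherian approximation, $(\sX,V,U,f)$ comes from a quadruple
$(\sX_0,V_0,U_0,f_0)$ over a noetherian affine scheme $T_0$, with the same
hypotheses on $\sX_0$, $V_0$, $U_0$. Over a noetherian base, the depth along the
complement is $\ge3$. This proves the first claim in that case, and the general
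case follows by passing to the limit.

Let $t\in T_0$ be in the image of $T$. By Lemma~\ref{unique}(2), the morphism
$f_0$ extends on the fibre $V_{0,t}$. Let $v\in V_{0,t}$. Choose a flat local map
$\cO_{V_0,v}\to A$ with $A$ complete, noetherian, with algebraically closed
residue field, and set $J=\fm_tA$. By flatness we have
$J^j/J^{j+1}=(\fm_t^j/\fm_t^{j+1})\otimes_{\kappa(t)}A/J$, and $A/J$ is flat over
$V_{0,t}$. So the hypotheses of Lemma~\ref{lefschetz} hold. With
Lemma~\ref{unique}(2), we see that $f_0$ extends over a neighbourhood of $v$ in
$V_0$. These neighbourhoods cover the image of $V$.
\end{proof}

\subsection{Extension using Tannaka duality}\label{ss:tannaka}

We use the following two forms of Tannaka duality.

\begin{theorem}[Bhatt, Hall--Rydh]\label{tannaka}
Let $W$ be a scheme.
\begin{itemize}
\item[\rm(1)] {\rm(\cite{Bh16}, Th.~1.5)} If $X$ is a quasi-compact,
quasi-separated algebraic space, then pullback identifies $\Hom(W,X)$ with the
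space of exact symmetric monoidal functors $\Perf(X)\to\Perf(W)$.
\item[\rm(2)] {\rm(\cite{HR19}, Th.~1.1)} If $\sX$ is a noetherian algebraic stack
with affine stabilizers and $W$ is excellent, then pullback identifies
$\Hom(W,\sX)$ with the groupoid of right exact symmetric monoidal functors
$\Coh(\sX)\to\Coh(W)$.
\end{itemize}
\end{theorem}

Let $k$ be an algebraically closed field. A {\em formal tower} is a regular tower
of $k$-schemes of the form $\Spec k[[x_1,\dots,x_d]]$. We say that a
quasi-separated $k$-stack $\sX$ of finite type has {\em property} (H) if, for all
formal towers, every $k$-morphism $U_\infty\to\sX$ extends to $V_\infty$.

\begin{proposition}\label{formal}
Among quasi-separated algebraic stacks of finite type over $k$:
\begin{itemize}
\item[\rm(1)] algebraic spaces have property {\rm(H)};
\item[\rm(2)] smooth stacks with affine diagonal have property {\rm(H)};
\item[\rm(3)] if $\sX\to\sY$ is a morphism, $Y\to\sY$ is a smooth surjection with
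$Y$ affine, and both $\sY$ and $\sX\times_\sY Y$ have property {\rm(H)}, then so
does $\sX$;
\item[\rm(4)] condition {\rm(R)} implies property {\rm(H)}.
\end{itemize}
\end{proposition}

\begin{proof}
Let $f=(f_n):U_\infty\to\sX$ be given. Write $\Perf^b(U_\infty)$ for the union of
the categories $\Perf^{[a,b]}(U_\infty)$, and similarly for $V_\infty$. By
Theorem~\ref{th-3}, restriction is an exact symmetric monoidal equivalence between
them. Since $\sX$ is quasi-compact, each perfect complex on it has bounded
amplitude. We obtain compatible exact symmetric monoidal functors
\[
\Phi_n:\Perf(\sX)\xrightarrow{\ f^*\ }\Perf^b(U_\infty)\simeq\Perf^b(V_\infty)
\longrightarrow\Perf(V_n),
\]
which preserve amplitude and restrict to $f_n^*$ on $U_n$.

(1) By Theorem~\ref{tannaka}(1), the $\Phi_n$ come from compatible morphisms
$V_n\to\sX$ extending the $f_n$. They are $k$-morphisms because $U_n$ is
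schematically dense in $V_n$ for $n$ large.

(2) Coherent sheaves on $\sX$ are perfect. Since $\Phi_n$ preserves complexes with
cohomology in degrees $\le0$, the functor $H^0\Phi_n:\Coh(\sX)\to\Coh(V_n)$ is
right exact, and $H^0\Phi_n(K)=H^0\Phi_n(H^0K)$ for every such complex $K$. Taking
for $K$ the derived tensor product of two sheaves, we see that $H^0\Phi_n$ is
symmetric monoidal. We conclude as in (1), using Theorem~\ref{tannaka}(2).

(3) Extend $U_\infty\to\sY$ to $V_\infty$. The algebraic space $V_n\times_\sY Y$ is
smooth and surjective over the complete, strictly local scheme $V_n$. So it has a
section, and each section over $V_n$ extends to a section over $V_{n+1}$. Hence
$V_\infty\to\sY$ lifts to $Y$. Then $f$ lifts to $\sX\times_\sY Y$, and this lift
extends.

(4) With the notation of (R), let $\sX\times_NN'\to\sY$ be the representable
morphism to a smooth stack. Its pullback to an affine atlas of $\sY$ is an
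algebraic space. So $\sX\times_NN'$ has property (H) by (1), (2), (3). Now apply
(1) and (3) to $\sX\to N$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th-2}]
We may assume that all the $Z_n$ have codimension $\ge3$ in the fibres. By
Lemmas~\ref{unique}(1) and~\ref{fibres}, restriction is fully faithful at each
level. It is therefore enough to show that each component $f_n$ of a morphism
$U_\infty\to\sX$ extends to $V_n$. By Lemma~\ref{fibres} we may assume that $T$ is
the spectrum of an algebraically closed field. Let $v\in V_n$ be a closed point.
The completed local rings of the $V_m$ at $v$, for $m\ge n$, form a formal tower.
By Proposition~\ref{formal}(4) and Lemma~\ref{unique}(2), the morphism $f_n$
extends over a neighbourhood of $v$.
\end{proof}

\subsection{Homogeneous morphisms to arbitrary stacks}\label{ss:homogeneous}

We work over an algebraically closed field $k$, and $\PP^\infty$ is the union of
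the linearly embedded $\PP^n$.

\begin{lemma}\label{linear}
Let $Y_n\subset\PP^n$ be closed subschemes, not all empty, with
$Y_n=Y_{n+1}\cap\PP^n$. Assume that there is an integer $c$ such that each $Y_n$
is locally defined by $c$ equations. Then the set $\bigcup Y_n$ contains a linear
subspace of $\PP^\infty$ of infinite dimension.
\end{lemma}

\begin{proof}
Once $Y_n$ is nonempty, the sequence $n-\dim Y_n$ is nondecreasing and bounded by
$c$. So it is equal to a constant $q$ for $n\ge n_0$. Choose homogeneous
coordinates $x_1,\dots,x_q,u_0,u_1,\dots$ such that $(x,u_0,\dots,u_{n-q})$ are
coordinates on $\PP^n$ for $n\ge n_0$, and such that $\{u=0\}$ does not meet
$Y_{n_0}$. The projection $u:Y_n\to\PP^{n-q}$ is finite. Its fibre over
$(1:0:\dots:0)$ does not depend on $n$; let $\ell$ be its length. By
semicontinuity, each irreducible component of $Y_n$ of dimension $n-q$ has degree
$\le\ell$.

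Let $\Gamma_n$ be the finite, nonempty set of nonzero effective $(n-q)$-cycles of
degree $\le\ell$ on $Y_n$. The hyperplane $\PP^n$ meets the cycles of
$\Gamma_{n+1}$ properly, whence a degree-preserving map $\Gamma_{n+1}\to\Gamma_n$.
Choose $(\gamma_n)\in\lim\Gamma_n$, of degree $d$. The direct image of $\gamma_n$
under the projection $(x_j:u)$ is a divisor with a unique equation of the form
\[
x_j^d+a_{j,1}(u)x_j^{d-1}+\dots+a_{j,d}(u)=0,
\]
where $a_{j,i}$ is a form of degree $i$. By the projection formula, these
equations are compatible as $n$ varies. Let $u\ne0$ be a common zero of the
$a_{j,i}$. For $n$ large there is a point $(x:u)$ in the support of $\gamma_n$,
and the equations force $x=0$. Thus $(0:u)\in Y_n$.

It remains to find a vector subspace of infinite dimension on which the finitely
many forms $a_{j,i}$ vanish. Suppose that they vanish on a subspace $W$ of finite
dimension. Their vanishing on $W+kw$ is a finite system of homogeneous equations
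of positive degree in $w$. It has a nonzero solution in any sufficiently large
subspace meeting $W$ trivially, and we continue by induction.
\end{proof}

\begin{proposition}\label{homogeneous}
Let $\sX$ be a $k$-stack of finite type with affine diagonal and with an action of
$\GG_m$. Let $f:E_\infty\to\sX$ be equivariant for the action of $\GG_m$ by
homotheties. Then each $f_n$ extends to $M_n$.
\end{proposition}

\begin{proof}
Let $W\subset M_\infty(k)$ be the space of matrices with rows $(t_1,t_2,\dots)$,
$(0,t_1,t_2,\dots)$, and so on, where almost all $t_i$ vanish. Every nonzero
element of $W$ has rank $r$. So $f$ induces a morphism
$\PP(W)\to[\sX/\GG_m]$.

Let $\sY\subset[\sX/\GG_m]$ be minimal among the reduced closed substacks that
contain the image of $\PP(W')$ for some subspace $W'\subset W$ of infinite
dimension, and fix such a $W'$. The reduced non-smooth locus $\sY'$ of $\sY$ is a
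proper closed substack of $\sY$. On an affine atlas of $\sY$, its ideal is
generated by some number $c$ of elements. Hence its preimage in $\PP(W')$ is
locally defined by $c$ equations. By Lemma~\ref{linear} and the minimality of
$\sY$, this preimage is empty. Therefore $f$ maps $W'\setminus\{0\}$ into the
preimage of $\sY\setminus\sY'$ in $\sX$, which is a smooth stack with affine
diagonal.

Write $W'$ as an increasing union of subspaces $W'_i$ of dimension $i$. Their
completions at the origin, with the punctured spectra as opens, form a formal
tower. By Proposition~\ref{formal}(2), the morphism $f$ extends over the completion
of $W'_3$. Take $n\ge r+2$ such that $W'_3\subset M_n$. We apply
Lemma~\ref{lefschetz} to $A=\widehat\cO_{M_n,0}$ and to the ideal of $W'_3$, and
then Lemma~\ref{unique}(2). We find that $f_n$ extends over a neighbourhood of the
origin. By equivariance, the largest open to which $f_n$ extends is stable under
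$k^\times$, so it is all of $M_n$. The smaller values of $n$ follow by restriction.
\end{proof}

\section{Homotopy fixed points}\label{s:fixed}

\subsection{The retraction}\label{ss:retraction}

We prove a more precise form of Theorem~\ref{th-1}, which describes $\sX^{hG}$ up
to isomorphism.

\begin{theorem}\label{precise}
Under the assumptions of Theorem~\ref{th-1}, restriction is an isomorphism of
stacks
\[
\lim_n\,\sHom^G(M_n,\sX)\xrightarrow{\ \sim\ }\sX^{hG}.
\]
\end{theorem}

\begin{proof}
It is enough to compare sections over an affine $S$-scheme, which we rename $S$.
We only use indices $n\ge r+2$. The complement of $E_n$ in $M_n$ has codimension
$n-r+1\ge3$ in each fibre, so $(M_n,E_n)$ is a smooth tower. An equivariant
structure on a morphism $W\to\sX$ is an isomorphism between two morphisms
$G\times W\to\sX$, subject to a cocycle condition on $G\times G\times W$. Since $G$
is flat and affine, Lemma~\ref{unique}(1) applies to
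$G^i\times E_n\subset G^i\times M_n$ for all $i$. Hence restriction is fully
faithful at each level, and an equivariant morphism $E_n\to\sX$ extends
equivariantly as soon as the underlying morphism extends.

Now let $(f_n)\in\sX^{hG}(S)$. In case (i), the $f_n$ extend by Theorem~\ref{th-2}.
In case (ii), they extend on the geometric fibres by
Proposition~\ref{homogeneous}, hence over $S$ by Lemma~\ref{fibres}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th-1}]
Let $\tilde f$ denote the extension to $M_\infty$ of a homotopy fixed point $f$.
The zero section $S\to M_n$ and the scalar multiplication $\Aff^1\times M_n\to M_n$
are $G$-equivariant and compatible with the inclusions. We set
\[
\rho(f)=\tilde f(0),\qquad h(t,f)=\big(v\mapsto\tilde f(tv)\big).
\]
If $f=\iota(x)$, then $\tilde f$ is the constant morphism with value $x$. The four
required isomorphisms follow.
\end{proof}

\begin{remark}
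The morphism $\iota$ is not an isomorphism in general. For $G=\GG_m$ acting on
$\sX=\Aff^1$ by homotheties, $\sX^G$ is the origin while $\sX^{hG}$ is the space of
linear forms on $M_\infty$. Nor can $E_\infty$ be replaced by some $E_n$ chosen
independently of $\sX$: if $n\ge r$ and $G$ is a nontrivial group over a field,
then $\sX=E_n$ receives an equivariant morphism from $E_n$ and has no fixed point.
\end{remark}

\subsection{Applications}\label{ss:applications}

The first application is the classification of torsors stated in the Introduction.

\begin{proof}[Proof of Corollary~\ref{cor-torsors}]
The stack $BH$ is smooth with affine diagonal. Let $G$ act trivially on it. Then
$(BH)^{hG}$ is the stack of $H$-torsors on $\Bgm G$, and
$(BH)^G=[\Hom(G,H)/H]$; see \cite{Ro22}, \S~4.4. Hence (1) follows from
Theorem~\ref{th-1}.

(2) The retraction $\rho$ takes a torsor on $\Aff^1\times\Bgm G$ to a morphism
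$\Aff^1\to[\Hom(G,H)/H]$. When $G$ is linearly reductive and $H$ is smooth,
$\Hom(G,H)$ is a smooth scheme in which all $H$-orbits are open (\cite{Bri21},
Th.~2). Since $\Aff^1$ is connected, the points $0$ and $1$ have conjugate images.

(3) By Theorem~\ref{precise}, the torsor extends to a compatible system of
$G$-equivariant $H$-torsors $P_n$ on the $M_n$, $n\ge0$. Here $M_0$ is a point. The
$G$-scheme $I_n=\Isom(P_0\times M_n,P_n)$ is smooth and affine over $M_n$, and $I_0$
has a canonical equivariant section. It is enough to show that each equivariant
section of $I_n$ extends to one of $I_{n+1}$.

Let $A$ be the ring of $M_{n+1}$ and $J$ the ideal of $M_n$. An equivariant section
over $A/J^j$ lifts to $A/J^{j+1}$ by smoothness. The obstruction to choosing an
equivariant lift lies in the $H^1$ of a $G$-module, which vanishes. We obtain
compatible equivariant maps of $A$-algebras $\Gamma(I_{n+1},\cO)\to A/J^j$. They
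respect the gradings defined by the scalars. In each degree, $A\to A/J^j$ is
bijective for $j$ large. So these maps come from an equivariant map of $A$-algebras
$\Gamma(I_{n+1},\cO)\to A$, which is the required section.
\end{proof}

The second application is a version of the Atiyah--Segal theorem in which no
completion occurs. We write $R(G)$ for the representation ring.

\begin{corollary}
Let $G\subset\GL_r$ be a closed subgroup scheme over a field. For all $a\le b$,
restriction is an equivalence
\[
\lim_n\,\Perf^{[a,b]}([M_n/G])\xrightarrow{\ \sim\ }\Perf^{[a,b]}(\Bgm G).
\]
An element of $\lim K_0(E_n/G)$ is the class of a perfect complex of bounded
amplitude on $\Bgm G$ if and only if it comes from $R(G)$.
\end{corollary}

\begin{proof}
For $n$ large, \eqref{depth} shows that restriction of complexes of amplitude in
$[a,b]$ from $G^i\times M_n$ to $G^i\times E_n$ is fully faithful for all $i$. By
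flat descent, restriction from $[M_n/G]$ to $E_n/G$ is fully faithful, and its
image consists of the complexes whose pullback to $E_n$ extends to $M_n$ with the
same amplitude. The first claim now follows from Theorem~\ref{th-3}.

By homotopy invariance of equivariant $K$-theory (\cite{Th87}, Th.~4.1), pullback
is an isomorphism $R(G)\to K_0([M_n/G])$. Its inverse is restriction to the origin.
Hence the class of a compatible system of complexes comes from the class in $R(G)$
of their common fibre at the origin. Conversely, the difference of two
representations $W,W'$ is the class of $W\oplus W'[1]$.
\end{proof}

\end{document}
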